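\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{construction}[lemma]{Construction}
\newcommand{\Ver}{\mathsf{Ver}_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\hH}{\widehat H}
\newcommand{\bH}{\mathbf H}
\newcommand{\sh}[1]{\langle #1\rangle}

\title[Elementary subgroups in the Verlinde category]{Elementary subgroups and support varieties for finite group schemes in the Verlinde category}
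\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group scheme in the Verlinde category $\Ver$, with $p\ge3$. It is proved that nilpotence of cohomology classes and projectivity of $G$-modules are detected, after field extension, on elementary subgroups. These are the finite quotients of $\mathbb M_r\times(\mathbb Z/p)^s$, where $\mathbb M_r$ is a formal group constructed here. When $G$ is infinitesimal, the spectrum of its cohomology is the variety of homomorphisms $\mathbb M_r\to G$, and support varieties are rank varieties. No unipotence is assumed, so the results apply to every Frobenius exact finite symmetric tensor category.
\end{abstract}

\maketitle

\section{Introduction}

For a finite group, nilpotence in cohomology and projectivity of modules can be tested on elementary abelian subgroups, by theorems of Quillen \cite{Q} and Chouinard \cite{Ch}. For an infinitesimal group scheme $G$ of height $r$, Suslin, Friedlander and Bendel \cite{SFB} identified the spectrum of the cohomology with the variety of homomorphisms $\mathbb G_{a(r)}\to G$. This led to detection theorems for all finite group schemes; see \cite{Be,Su}. Supergroups need a larger family of test objects. Benson, Iyengar, Krause and Pevtsova \cite{BIKP} determined one for unipotent finite supergroup schemes, and asked what happens without unipotence. Drupieski and Kujawa \cite{DK1,DK2} proposed a description of the spectrum for infinitesimal supergroups, and proved it in the unipotent case.

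In characteristic $p>3$, supergroups do not exhaust the natural setting for these questions. Super vector spaces form a small part of the Verlinde category $\Ver$, a semisimple symmetric tensor category with simple objects $L_1=\one,L_2,\dots,L_{p-1}=\Pi$. Etingof and Ostrik \cite{EO2} proved that a finite symmetric tensor category has a fibre functor to $\Ver$ precisely when its Frobenius functor is exact. Such categories are therefore governed by finite group schemes in $\Ver$. In this paper we find the elementary subgroups in that generality.

Throughout, $k$ is an algebraically closed field of characteristic $p\ge3$. In Section~\ref{se:U} we construct a graded cocommutative Hopf algebra $U$ in $\Ver$. It has one generator and one relation of type $L_a$ for each $a$. For $r\ge1$ there is a Hopf algebra $U_r$ whose underlying algebra is
\[
U\otimes k[u_0,\dots,u_{r-2}]/(u_0^p,\dots,u_{r-2}^p).
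\]
We view $U_r$ as the group algebra of a formal group $\mathbb M_r$.

\begin{definition}
A finite group scheme $E$ in $\Ver$ is \emph{elementary} if $kE$ is a quotient Hopf algebra of some $U_r\otimes k(\mathbb Z/p)^s$.
\end{definition}

A class $\theta\in\Ext^n_G(\one,N)$ is \emph{nilpotent} if $\theta^{\otimes m}\in\Ext_G^{nm}(\one,N^{\otimes m})$ is zero for some $m$.

\begin{theorem}\label{th:detect}
Let $G$ be a finite group scheme in $\Ver$, and $N$ a $G$-module, possibly of infinite length.
\begin{enumerate}[\quad\rm(i)]
\item A class in $\Ext^{>0}_G(\one,N)$ is nilpotent if and only if, for every algebraically closed field $K\supseteq k$, its restriction to every elementary subgroup of $G_K$ is nilpotent.
\item The module $N$ is projective if and only if, for every such $K$, the restriction of $N_K$ to every elementary subgroup of $G_K$ is projective.
\end{enumerate}
\end{theorem}

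Set $H(G)=\bigoplus_n\Ext^n_G(\one,\Pi^{\otimes n})$. This is a commutative ring, and $H(U)=k[\zeta]$ with $\zeta$ of degree one. Let $V_r(G)$ be the affine variety of Hopf algebra maps $\alpha\colon U_r\to kG$. Restricting to $U$ along $\alpha$ and setting $\zeta=1$ gives a point $\ev_\alpha\colon H(G)\to k$.

\begin{theorem}\label{th:spectrum}
Let $G$ be a finite group scheme in $\Ver$, and $N$ a $G$-module of finite length.
\begin{enumerate}[\quad\rm(i)]
\item The algebra $H(G)$ is finitely generated, and $\bigoplus_n\Ext^n_G(\one,\Pi^{\otimes n}\otimes N)$ is a finitely generated module over it.
\item If $G$ is infinitesimal of height at most $r$, there is a homeomorphism $V_r(G)\cong\Spec H(G)$ taking $\alpha$ to $\ev_\alpha$.
\item In that case $\ev_\alpha$ lies in the support variety of $N$ if and only if $\alpha^*N$ has infinite projective dimension over $U$.
\end{enumerate}
\end{theorem}

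If $\mathcal C$ is a Frobenius exact finite symmetric tensor category, then $\mathcal C\boxtimes\Ver$ is the category of modules over such a $G$. The passage from $\mathcal C$ to $\mathcal C\boxtimes\Ver$ changes neither projectivity nor $\Ext$ groups, so both theorems apply to $\mathcal C$.

Part (i) of Theorem~\ref{th:spectrum} is due to Friedlander and Suslin \cite{FS} for group schemes, and to Drupieski \cite{Dr} for supergroups. In general it is a case of \cite[Conjecture~2.18]{EO1}. Here it is a step towards the explicit statements (ii) and (iii).

The argument in \cite{BIKP} proceeds by induction on maximal subgroups, which requires unipotence. We work instead with an algebra $B$ of functions on a space of maps from $\mathbb M_r$. After inverting $\zeta$, this algebra is a resolution of the trivial $G$-module, and its cohomology localises to the maps that are homomorphisms. The idea of using symmetric algebras as resolutions comes from the complexes of Troesch \cite{Tr} and their use by Touz\'e \cite{To}. Already for super vector spaces those complexes have extra cohomology \cite{DK3}. The generators of $U$ are exactly what is needed to cancel the extra classes; this is Proposition~\ref{pr:sym}.

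\subsection*{Looking ahead}
Coulembier and Flake \cite{CF} have shown that every finite symmetric tensor category in characteristic $p$ fibres over a higher Verlinde category $\mathsf{Ver}_{p^n}$. Our arguments use the semisimplicity of $\Ver$, and we do not determine the elementary subgroups for $n>1$.

\subsection*{Structure of the paper}
Part 1 constructs $U_r$ and computes the symmetric powers of its free modules, up to modules on whose cohomology $\zeta$ is nilpotent. Part 2 introduces $B$, constructs a finite model for it at each point of $V_r(G)$, and deduces the two theorems.

\part{The universal one-parameter subgroup}

\section{Group schemes in the Verlinde category}

The category $\Ver$ is the semisimplification of the category of finite dimensional $k[u]/(u^p)$-modules, with $u$ primitive. The object $L_a$ is the image of the Jordan block of size $a$. It is self-dual, and $\Pi\otimes L_a\cong L_{p-a}$. The objects $\one$ and $\Pi$ span the category of super vector spaces. We allow infinite direct sums throughout.

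An \emph{element} of an object $X$ is a vector in $X^\natural=\Hom(\one,X)$. For $2\le a\le p-1$ one has
\begin{equation}\label{eq:sym}
\Sym^{p-a}L_a\cong\Pi^{\otimes(p-a)},\qquad \Sym^jL_a=0\quad(j>p-a);
\end{equation}
see \cite{EOV,Et}. We use three consequences.
\begin{enumerate}[\quad\rm(a)]
\item If $X$ has finite length, then $\Sym X$ is the tensor product of the polynomial ring $\Sym X^\natural$ and a local algebra of finite length.
\item In a commutative algebra $O$, each subobject $L_a$ with $a\ne1$ generates a nilpotent ideal. So $O$ and $O^\natural$ have the same field-valued points.
\item If an element $f$ of $O\otimes O'$ has component $\sum f_i\otimes f'_i$ in $O^\natural\otimes O'^\natural$, then $f^p=\sum f_i^p\otimes f_i'^p$.
\end{enumerate}

A commutative Hopf algebra has \emph{height at most $r$} if $f^{p^r}=0$ for all elements $f$ of its augmentation ideal. By (c), whenever its dual acts on a commutative algebra, the $p^r$th powers of elements are invariant. The same holds for the graded dual of a connected graded Hopf algebra.

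A \emph{finite group scheme} $G$ is given by a commutative Hopf algebra $k[G]$ of finite length. A $G$-module is a module in $\Ver$ over the dual $kG$. By (b), $G=G^0\rtimes\pi$, where $\pi=G(k)$ is a finite group and $k[G^0]$ is local. We call $G$ \emph{infinitesimal} if $G=G^0$.

For a cocommutative Hopf algebra $A$ and an $A$-module $M$, let $H^n(A,M)$ be the object representing $X\mapsto\Ext^n_A(X,M)$ on objects with trivial action. The ring $H(A)=\bigoplus_n\Ext_A^n(\one,\Pi^{\otimes n})$ is commutative, because the symmetry of $\Pi[1]$ with itself is trivial. It acts centrally on the derived category by tensor product. The \emph{support variety} of a module is the zero set of the ideal annihilating its identity map.

\section{The Hopf algebras $U$ and $U_r$}\label{se:U}

We call internal degrees \emph{weights}, and write $M\sh w$ for $M$ with its weights raised by $w$.

\begin{theorem}\label{th:U}
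There is a connected, positively graded, cocommutative Hopf algebra $U$ in $\Ver$, of finite length in each weight, with the following properties.
\begin{enumerate}[\quad\rm(i)]
\item For $n\ge1$ one has $H^n(U,\one)\cong\bigoplus_{d=0}^{p-2}\Pi^{\otimes n}\otimes L_{d+1}\sh{d-np}$.
\item Let $\zeta$ span $\Ext^1_U(\one,\Pi)$. Multiplication by $\zeta$ is an isomorphism $H^n(U,\one)\to H^{n+1}(U,\Pi)$ for $n\ge1$.
\item If $0\to\one\xrightarrow{i}Y\to L_a\to0$ is a nonsplit extension of $U$-modules, then the class $i^{\otimes(p-1)}\in\Ext^0_U(\one,Y^{\otimes(p-1)})$ is killed by a power of $\zeta$.
\end{enumerate}
\end{theorem}

\begin{proof}
We obtain the graded $U$-modules as the heart of a $t$-structure, as one does for mixed Tate motives.

Bigrade $\Lambda=k[u,\tau]/(u^p)$ by $|u|=(2,0)$ and $|\tau|=(1,-1)$. The second degree is the weight. Let $\mathcal F$ be the stable category of finitely generated bigraded $\Lambda$-modules that are free over $k[\tau]$. It is a rigid tensor triangulated category under $\otimes_{k[\tau]}$, with $u$ primitive.

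For $1\le a\le p-1$, let $J_a$ be the Jordan block with basis in bidegrees $(1-a,0),(3-a,0),\dots,(a-1,0)$, tensored with $k[\tau]$. These blocks are restrictions of the simple tilting modules for $SL_2$. Hence in $\mathcal F$ their tensor products decompose, without shifts, by the fusion rules of $\Ver$. The object $\Sigma J_b$ is $J_{p-b}$ with its first degree lowered by $p$.

The stable maps from the trivial module to the block of size $d+1$ are spanned by its socle, which has first degree $d$. So a map $J_a\sh w\to\Sigma^nJ_b\sh{w'}$ is the product of a stable map of some degree $d$ and $\tau^{np-d}$. Explicitly,
\begin{equation}\label{eq:hom}
\Hom_{\mathcal F}(J_a\sh w,\Sigma^nJ_b\sh{w'})\cong\Hom(L_a,\Pi^{\otimes n}\otimes L_{d+1}\otimes L_b)
\end{equation}
if $w'-w=np-d\ge0$ with $0\le d\le p-2$, and the left side vanishes otherwise.

In particular there are no such maps for $n<0$. For $n=0$, the objects $J_a\sh w$ span a semisimple tensor subcategory, equivalent to the graded objects of $\Ver$. By \cite[1.3.13, 1.3.14], their closure $\mathcal S$ under extensions is the heart of a bounded $t$-structure on the triangulated subcategory they generate. It is closed under tensor products and duals.

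Let $\zeta\colon\one\to\Sigma J_{p-1}\sh p$ be the map $\tau^p$. It defines an extension
\[
0\to\Pi\sh p\to Z\to\one\to0
\]
in $\mathcal S$. For $n\ge1$, multiplication by $\zeta$ is bijective on the groups \eqref{eq:hom}. Hence $\Hom_{\mathcal F}(M\otimes Z,\Sigma^nM')=0$ for $n\ge2$, first for simple $M,M'$, and then for all $M,M'\in\mathcal S$. So every map $M\to\Sigma^nM'$ with $n\ge2$ is killed by the epimorphism $M\otimes Z\to M$. By \cite[3.1.16, 3.1.17], $\Ext^n_{\mathcal S}(M,M')=\Hom_{\mathcal F}(M,\Sigma^nM')$ for all $n$.

Reduction modulo $\tau$ kills the groups \eqref{eq:hom} for $n\ge1$. It therefore gives an exact faithful symmetric tensor functor from $\mathcal S$ to graded objects of $\Ver$, which is the identity on the semisimple subcategory. By Tannakian reconstruction \cite[\S8]{De}, $\mathcal S$ is the category of graded comodules of finite length over a graded commutative Hopf algebra $O_1$ in $\Ver$.

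All simple comodules are trivial. By \eqref{eq:hom} with $n=1$, the primitive subobject of $O_1$ is $\bigoplus_{a=1}^{p-1}L_a\sh{-a-1}$. So $O_1$ is connected, negatively graded, and of finite length in each weight. Let $U$ be its graded dual. Then $\mathcal S$ is the category of graded $U$-modules of finite length, and (i) and (ii) follow.

For (iii), the space $\Ext^1_U(L_a,\one)$ is one dimensional, so we may take $Y\in\mathcal S$. Its class remains nonzero on setting $\tau=1$. After this specialisation $i$ is a nonsplit map of $k[u]/(u^p)$-modules. Its image thus lies in $uY$, and it factors through the socle of the block of size two. If $v$ generates that block, then $(uv)^{\otimes(p-1)}=-u^{p-1}(v^{\otimes(p-1)})$. So $i^{\otimes(p-1)}$ is stably zero at $\tau=1$. Being homogeneous, it is killed in $\mathcal F$ by a power of $\tau$, and hence by a power of $\zeta$.
\end{proof}

\begin{corollary}\label{co:U}
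The Hopf algebra $O_1$ has height one, and $U$ is generated in weights at most $p$. There is an exact sequence
\begin{equation}\label{eq:W}
0\to U\otimes W\to U\to Z\to0,\qquad W=\bigoplus_{a=1}^{p-2}L_a\sh{a+1}.
\end{equation}
\end{corollary}

\begin{proof}
By (c), the $p$th powers of elements of $O_1$ form a Hopf subalgebra, with weights divisible by $p$. If it were nontrivial, it would contain a nonzero primitive element. But the primitive elements are spanned by a single element $\lambda$, of weight $-2$.

The generators of $U$ are dual to $H^1(U,\one)$. The long exact sequence for $Z$, together with (i) and (ii) of the theorem, gives the minimal resolution \eqref{eq:W}.
\end{proof}

The primitive subobjects $\Pi$ and $k\lambda$ of $O_1$ generate Hopf subalgebras. Dually, $U$ has two Hopf quotients: the exterior algebra $Z$ on an odd generator $\sigma$, and $J=k[u]/(u^p)$.

\begin{construction}
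Fix $r\ge1$ and set $q=p^r$. Multiply the weights of $O_1$ and $U$ by $q/p$, so that $\zeta$ has weight $-q$. Put
\[
O_r=O_1[T]/(T^{q/p}-\lambda),
\]
with $T$ primitive of weight $-2$. This Hopf algebra has height $r$. Let $U_r$ be its graded dual.

As a coalgebra, $O_r$ is the tensor product of $O_1$ and the span of the $T^i$ with $i<q/p$. So as an algebra
\[
U_r=U\otimes\Gamma,\qquad\Gamma=k[u_0,\dots,u_{r-2}]/(u_0^p,\dots,u_{r-2}^p).
\]
It is generated in weights at most $q$. The projection $U_r\to U$ is a map of Hopf algebras. The inclusion $U\to U_r$ is only a map of algebras, but its dual $O_r\to O_1$ is $O_1$-linear. Consequently, if $M'$ is inflated from $U$, then
\begin{equation}\label{eq:res}
(M\otimes M')|_U=M|_U\otimes M'.
\end{equation}
\end{construction}

\begin{example}
This example is not needed for the proofs. The largest quotient algebra of $U$ in super vector spaces has generators $u$ and $\sigma$, of weights $2$ and $p$ before rescaling. It has relations in weights $p+2$ and $2p$. The first is $[u,\sigma]$, since $\lambda\zeta\ne0$. The second involves both $\sigma^2$ and $u^p$, since $\zeta^2\ne0$ and $J$ is acyclic in the sense of the next section. So the corresponding quotient of $U_r$ is
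\[
k[u_0,\dots,u_{r-2},u,\sigma]/(u_0^p,\dots,u_{r-2}^p,\sigma^2-u^p),
\]
the Hopf superalgebra studied in \cite{DK2}. Imposing $u^{p^m}=0$ gives the group algebra of the Witt elementary supergroup $E^-_{m,r}$ of \cite{BIKP}.
\end{example}

\section{Acyclic modules}

For a $U$-module $M$, set $\hH(M)=H^*(U,M)[\zeta^{-1}]$; this means inverting $\zeta^2\in\Ext_U^2(\one,\one)$. We call $M$ \emph{acyclic} if $\hH(M)=0$. A map is an \emph{equivalence} if it induces an isomorphism on $\hH$. These terms apply to $U_r$-modules by restriction to $U$. A module is \emph{bounded} if it is graded, with weights bounded below.

\begin{lemma}\label{le:acyclic}
\begin{enumerate}[\quad\rm(i)]
\item $M$ is acyclic if and only if $H^n(U,M)=0$ for $n\ge2$. Modules of finite projective dimension are acyclic.
\item A graded module is acyclic if it has a filtration, finite in each weight, with acyclic quotients.
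\item If $M$ and $M'$ are bounded $U_r$-modules and $M$ is acyclic, then so is $M\otimes M'$.
\item If a finite complex of $U_r$-modules has finite projective dimension over $U$, then so does its tensor product with any $U_r$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:W}, multiplication by $\zeta$ is bijective on $H^n(U,M)$ for $n\ge2$. It acts through $\Ext_U^*(M,M)$. This proves (i).

In a fixed degree and weight, the complex given by the minimal resolution of $\one$ involves only finitely many weights of $M$. This proves (ii), and (iii) follows on filtering $M'$ by weight.

The augmentation ideal of $\Gamma$ is central and nilpotent. So every $U_r$-module has a finite filtration with quotients inflated from $U$, and (iv) follows from \eqref{eq:res}.
\end{proof}

The next statement is a fixed point theorem in the spirit of Smith theory.

\begin{lemma}\label{le:fixed}
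Let $O$ be a local commutative $U$-algebra of finite length, on which the augmentation ideal $U^+$ acts nilpotently. If $O$ is not acyclic, then the residue map $O\to\one$ is $U$-linear.
\end{lemma}

\begin{proof}
Let $I$ be the largest proper $U$-stable ideal, and put $O'=O/I$. If $O'$ were acyclic, cup products would show that its modules $I^j/I^{j+1}$ are acyclic, and then $O$ would be too. So $O'$ is not acyclic.

The radical of $O'$ has no nonzero invariant subobject, since this would generate a proper stable ideal. Hence if $O'\ne\one$, a simple submodule of $O'/\one$ gives a nonsplit extension $\one\subset Y\subseteq O'$. The unit of $O'$ factors through $\one\to Y^{\otimes(p-1)}$. Theorem~\ref{th:U}(iii) then makes $O'$ acyclic, a contradiction.
\end{proof}

Applied to $k[\lambda]/(\lambda^p)$, the lemma shows that $J$ is acyclic.

For a finite group scheme $G$ and a $kG\otimes U$-module $M$, set
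\[
\bH_G(M)=\Ext^*_{kG\otimes U}(\one,M)[\zeta^{-1}].
\]
We let $\theta\in H(G)$ of degree $n$ act on it as the operator $\theta\zeta^{-n}$, of degree zero. If $U$ acts trivially on $N$, then
\begin{equation}\label{eq:kunneth}
\bH_G(N)=\bigl(H^*(G,N)\otimes\hH(\one)\bigr)^\natural.
\end{equation}

When $M$ is graded, we always assume that $G$ preserves weights. The \emph{defect} of a class is then $q\cdot\text{degree}+\text{weight}$, so that $\zeta$ has defect zero. In \eqref{eq:kunneth}, $H^n(G,N)$ contributes to the defects $qn+dq/p$ with $0\le d\le p-2$. The part of degree zero and defect $qn$ is $\Ext^n_G(\one,\Pi^{\otimes n}\otimes N)$.

\begin{lemma}\label{le:vanish}
If $M$ is bounded and acyclic, then $\bH_G(M)=0$.
\end{lemma}

\begin{proof}
In the spectral sequence $\Ext^i_G(\one,H^j(U,M))$, only $j=0,1$ occur. So the weights of the abutment are bounded below, uniformly in the degree. But $\zeta$ has negative weight.
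\end{proof}

\begin{lemma}\label{le:eigen}
Let $\pi$ be a finite group and $M$ a $k\pi\otimes U_r$-module. Suppose that $\nu\in H(U_r)$ has degree $n$ and restricts to $c\zeta^n$ on $U$. Then the operator $\zeta^{-n}(M\otimes\nu)-c$ on $\bH_\pi(M)$ is nilpotent.
\end{lemma}

\begin{proof}
Since $U_r\otimes_U\one=\Gamma$, we have $\Ext_{k\pi\otimes U}(\one,M)=\Ext_{k\pi\otimes U_r}(\Gamma,M)$. By centrality, $\nu$ acts through its image in
\[
\Ext^n_{U_r}(\Gamma,\Gamma\otimes\Pi^{\otimes n})=\zeta^n\otimes\Gamma.
\]
This image is $\zeta^n\otimes\gamma$, where $\gamma$ has augmentation $c$.
\end{proof}

\section{Symmetric powers of free modules}

For a vector space $Y$ of elements, write $k[Y^{e}]$ for the algebra generated by their $e$th powers, where $e$ is a power of $p$. In this section $L$ is an object of finite length, graded in nonnegative weights.

\begin{proposition}\label{pr:sym}
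The inclusion $k[(L^\natural)^p]\to\Sym(U\otimes L)$ is an equivalence.
\end{proposition}

\begin{proof}
We use the weights of Theorem~\ref{th:U}. By Lemma~\ref{le:acyclic}(iii) we may assume that $L$ is simple, and then that it has weight zero. By \eqref{eq:W}, the module $M=U\otimes L$ has a filtration with
\[
F^i=U\otimes W^{\otimes i}\otimes L,\qquad\gr M=Z\otimes T(W)\otimes L,
\]
where $T(W)$ is the tensor algebra. This gives a multiplicative spectral sequence from $\hH(\Sym\gr M)$ to $\hH(\Sym M)$. It is finite in each polynomial degree, cohomological degree and weight.

\emph{Step 1: the first page.}
The algebra $\Sym(Z\otimes L_a\sh w)$ is the de Rham complex $\Sym(L_a)\otimes\Sym(\Pi\otimes L_a)$, with differential $\sigma$. The Euler homotopy shows that it is exact in polynomial degrees prime to $p$. Its cohomology is as follows; compare \cite{Et}.
\begin{itemize}
\item For $a=1$, it is $k[z^p]\otimes\Lambda(z^{p-1}dz)$.
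\item For $2\le a\le p-2$, the complex ends in polynomial degree $p$, by \eqref{eq:sym}. There it equals $\Sym^{p-a}L_a\otimes\Sym^aL_{p-a}\cong\Pi$. So the cohomology is an exterior algebra on this class.
\item For $a=p-1$, it is a Koszul complex, with cohomology $\one$.
\end{itemize}
An exact complex is a free $Z$-module, and so is acyclic. The first page is therefore the tensor product of $\hH(\one)$ and a free supercommutative algebra on generators of polynomial degree $p$:
\begin{itemize}
\item an even generator of weight $pw$, for each summand $\one\sh w$ of $T(W)\otimes L$;
\item an odd generator of weight $p(w+a)$, for each summand $L_a\sh w$ with $a\le p-2$.
\end{itemize}

\emph{Step 2: the differentials.}
The even generators lift to $p$th powers in $\Sym M$. These are invariant, so the even generators are permanent cycles.

Differentials preserve weight and polynomial degree, and all generators have weight divisible by $p$. The only part of $\hH^1(\one)$ with such a weight is spanned by $\zeta$. So a differential takes an odd generator of weight $p(v-1)$ to $\zeta$ times a linear combination of even generators of weight $pv$.

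By induction, each page is a tensor product of Koszul complexes and a factor with zero differential. The next page is free over $\hH(\one)$ on the generators that have not been paired off.

\emph{Step 3: every even generator of positive weight is hit.}
Suppose that one survives. It is represented by $z^p$, with $z$ an element of $U^+\otimes L$. Steps 1 and 2 also apply to $\overline M=M/F^n$. For large $n$, the same generator survives for $\overline M$. It is a polynomial generator of the last page, so $z^p$ is not nilpotent in $\hH(\Sym\overline M)$.

The algebra $\Sym\overline M$ is finite and free over the invariant polynomial ring $R=k[(\overline M^\natural)^p]$. So its cohomology is finite over $R$ in each degree. Choose a maximal ideal $\mathfrak m$ in the support of $\hH(\Sym\overline M)$ with $z^p\notin\mathfrak m$. Apply Nakayama's lemma along a regular sequence generating $\mathfrak m$. It shows that the local algebra $\Sym\overline M/(\mathfrak m)$ is not acyclic.

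By Lemma~\ref{le:fixed}, its residue map is $U$-linear. That map therefore kills $z$, contradicting $z^p\notin\mathfrak m$.

\emph{Step 4: counting.}
We have $T(W)\otimes L=L\oplus(W\otimes T(W)\otimes L)$. So for $v>0$, the number of even generators of weight $pv$ is
\[
\sum_{a=1}^{p-2}\dim\Hom\bigl(L_a,(T(W)\otimes L)_{v-a-1}\bigr).
\]
This is also the number of odd generators of weight $p(v-1)$. By Step 3, all the odd generators are paired off. Only the even generators of weight zero remain, and they generate $k[(L^\natural)^p]$.
\end{proof}

\begin{theorem}\label{th:sym}
The inclusion $k[(L^\natural)^q]\to\Sym(U_r\otimes L)$ is an equivalence.
\end{theorem}

\begin{proof}
For $0\le j\le r$, let $\Gamma_j=k\mathbb G_{a(j)}$ be the Hopf quotient of $U_r$ dual to the subalgebra generated by $T^{p^{r-j}}$. For $j\ge1$, the algebra $U$ acts on it through $J$, as the top generator.

Let $\gamma_i\in\Gamma$ be dual to $T^i$. Since $O_1$ has height one, (c) gives the action of $U_r$ on the $p$th power of an element: it is the coaction
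\[
z^p\longmapsto\sum_{i<q/p}(\gamma_iz)^p\otimes T^{pi}.
\]
So the $p$th powers of elements of $\Gamma\otimes L^\natural$ span a submodule $Q$. It is a free $\Gamma_{r-1}$-module on $(L^\natural)^p$.

Filter $U_r\otimes L$ by the weight of the factor $\Gamma$. The associated graded module is $U\otimes(\Gamma\otimes L)$, inflated from $U$. By Proposition~\ref{pr:sym} and Lemma~\ref{le:acyclic}(ii), the inclusion $\Sym Q\to\Sym(U_r\otimes L)$ is an equivalence.

It remains to show that $k[z^{p^j}]\to\Sym(\Gamma_jz)$ is an equivalence. This is Troesch's theorem \cite{Tr}, and we recall a proof. The argument just given, with $J$ in place of $U$, reduces $j$ to $j-1$ once the case $j=1$ is known.

For $j=1$, the modules $\Lambda^iJ$ with $0<i<p$ are free, and $\Lambda^pJ$ is trivial. So the Koszul complex shows that $\Sym^nJ$ is free for $0<n<p$, and stably isomorphic to $\Sym^{n-p}J$ for $n\ge p$. When $p$ divides $n$, the submodule $kz^n$ is a summand, split by $J\to k$. Hence $\Sym J/k[z^p]$ is a free $J$-module, and so is acyclic.
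\end{proof}

\begin{corollary}\label{co:finite}
Suppose that $L$ has weight zero. Let $A$ be the quotient of $\Sym(U_r^+\otimes L)$ by the $q$th powers of the elements of $U_r^+\otimes L$ of weight at most $q$. Then the part of $A$ in polynomial degree $j$ is acyclic for all large $j$.
\end{corollary}

\begin{proof}
By \eqref{eq:W}, $U^+$ is an extension of $\Pi\sh q$ by $U\otimes W$. So $M=U_r^+\otimes L$ has a finite filtration with $\gr M=(U\otimes L')\oplus L''$, inflated from $U$. Here $L'=(W\oplus\Gamma^+)\otimes L$, and $L''=\Pi\sh q\otimes L$ has trivial action. Both lie in weights at most $q$.

Lift a homogeneous basis of $(L'\oplus L'')^\natural$ to elements $z_i$ of $M$. By Proposition~\ref{pr:sym}, the associated graded algebra of $\Sym M/(z_i^q)$ is equivalent to
\[
\bigl(k[(L'^\natural)^p]\otimes\Sym L''\bigr)/(z_i^q),
\]
which has finite length. So $\Sym M/(z_i^q)$ is acyclic in large polynomial degrees. The algebra $A$ is its quotient by a finite regular sequence of invariant homogeneous elements.
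\end{proof}

\part{The detection theorem}

\section{An algebra of arcs}\label{se:arcs}

Fix $G=G^0\rtimes\pi$, and $r\ge1$ such that $O=k[G^0]$ has height at most $r$. Let $G^0$ act on $O$ by left translation, and $\pi$ by conjugation. With $\varepsilon$ the counit, set
\[
B=\Sym(U_r\otimes O)\big/\bigl(z^q-\varepsilon(z)^q:z\in O^\natural\bigr).
\]
This is a bounded commutative algebra, with commuting actions of $G$ and $U_r$. Its part $B_0$ of weight zero is local of finite length. The $K$-points of $B$ are the morphisms $\gamma\colon U_r\to KG^0$ in $\Ver$ with $\gamma(1)=1$.

Let $S\subseteq B$ be generated by the $q$th powers of the elements of $U_r^+\otimes O$ of weight at most $q$. It is a polynomial ring in finitely many variables, and $B$ is free over it. It is stable under $\pi$, and fixed by $G^0$ and $U_r$.

A Hopf algebra map $U_r\to KG^0$ is determined by its values in weights at most $q$, and these are subject to polynomial equations. So, up to a Frobenius twist, $V=V_r(G^0)$ is a closed $\pi$-stable cone in $\Spec S$.

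Divide the equivalence in Theorem~\ref{th:sym} by the regular sequence $z^q-\varepsilon(z)^q$. This shows that $\one\to B$ is an equivalence. By Lemma~\ref{le:vanish}, for every $G$-module $N$,
\begin{equation}\label{eq:resolution}
\bH_G(N)\cong\bH_G(B\otimes N).
\end{equation}

An element $t\in S^\pi$ of weight $qn$ is a class of degree zero and defect $qn$ in $\bH_G(B)$. By \eqref{eq:kunneth} and \eqref{eq:resolution}, it corresponds to a class $\iota(t)\in H(G)$ of degree $n$. Tensoring with $N$ shows that, under \eqref{eq:resolution}, multiplication by $t$ is the action of $\iota(t)$. In particular
\[
\iota\colon S^\pi\to H(G)
\]
is a ring homomorphism.

\begin{proposition}\label{pr:equations}
If a homogeneous element $t\in S^\pi$ vanishes on $V$, then $\iota(t)$ is nilpotent.
\end{proposition}

\begin{proof}
Let $D=B^{G^0}$, and let $I\subseteq D$ be the ideal generated by $U_r^+D$. We claim that every point of $D/I$, over an algebraically closed field $K$, lies in $V$.

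The $q$th power of every element of $B$ lies in $D$. So the point extends to a point $\gamma$ of $B$. Let $R$ be the commutative convolution algebra dual to $K\otimes U_r$, or any of its truncations by weight. The action of $U_r$ gives an $R$-valued point $\widetilde\gamma$ of $B$, corresponding to $(v,u)\mapsto\gamma(vu)$. Since $\gamma$ kills $I$, the points $\widetilde\gamma$ and $\gamma$ agree on $D$.

For a variable point $\beta$ of $B$, the element $g=\beta(1)$ is invertible. The coordinates of
\[
g^{-1}\beta(u)\qquad\text{and}\qquad\Delta(g)^{-1}(g\otimes g)
\]
are unchanged when $\beta$ is multiplied on the left by a grouplike element. So they lie in $D$. Comparing their values at $\widetilde\gamma$ and $\gamma$, the first gives $\gamma(vu)=\gamma(v)\gamma(u)$. The second says that $\gamma$ preserves the comultiplication. This proves the claim, and hence $t^m\in I$ for some $m$.

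Choose a graded subobject $L'\subseteq D$ of finite length, and put $L=k\pi\otimes L'$. There is an induced $\pi$-equivariant map of $U_r$-algebras $P=\Sym(U_r\otimes L)\to D$. For $L'$ large enough, $t^m$ lifts to an element $f$ of the kernel of $P\to\Sym L$. Then $f'=\prod_{g\in\pi}g(f)^q$ lies in that kernel, is invariant under $\pi$ and $U_r$, and maps to a power of $t$.

The group $\pi$ permutes a basis of $L^\natural$. So projection along monomials gives an equivariant retraction of modules
\[
P\to\Sym L\to k[(L^\natural)^q].
\]
Its kernel $C$ contains $f'$, and is acyclic by Theorem~\ref{th:sym}. Thus a power of $t$ factors through $\bH_G(C)$, which is zero by Lemma~\ref{le:vanish}.
\end{proof}

\section{A finite model at a one-parameter subgroup}

Everything above commutes with extension of algebraically closed fields. So in this section we consider a $k$-point $\alpha$ of $V$. Let $\pi_\alpha$ be its stabiliser in $\pi$, and put
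\[
G_\alpha=G^0\rtimes\pi_\alpha,\qquad B_\alpha=B\otimes_Sk_\alpha,
\]
where $k_\alpha$ is the residue field of $S$ at $\alpha$. For a $G$-module $N$, we regard $\alpha^*N$ as a module over $k\pi_\alpha\otimes U_r$.

Let $O_\alpha$ be $O$, with $U_r$ acting by right translation through $\alpha$. The action map $U_r\otimes O\to O_\alpha$ induces a surjection of algebras $B_\alpha\to O_\alpha$, equivariant for $G_\alpha$ and $U_r$.

Let $\mathcal M$ be an equivariant $O_\alpha$-module, and put $M=\mathcal M^{G^0}$. The structure theorem for Hopf modules gives $\mathcal M\cong O_\alpha\otimes M$. So $\mathcal M\otimes N$ is injective over $G^0$, with invariants $M\otimes\alpha^*N$. Hence, naturally in $N$ in the derived category,
\begin{equation}\label{eq:shapiro}
\bH_{G_\alpha}(\mathcal M\otimes N)\cong\bH_{\pi_\alpha}(M\otimes\alpha^*N).
\end{equation}

\begin{lemma}\label{le:inverse}
If $G$ is infinitesimal, then $\ev_\alpha(\iota(t))=t(\alpha)$ for all $t\in S$.
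\end{lemma}

\begin{proof}
In $\bH_G(B)$ we have $t=\iota(t)\cdot1$. Map this equation to $\bH_G(O_\alpha)$, which is $\hH(\one)^\natural$ by \eqref{eq:shapiro}. The left side becomes $t(\alpha)$, and the right side becomes $\ev_\alpha(\iota(t))$.
\end{proof}

\begin{proposition}\label{pr:model}
There is an equivariant quotient algebra $\overline B_\alpha$ of $B_\alpha$, local of finite length and surjecting onto $O_\alpha$, such that
\[
\bH_{G_\alpha}(B_\alpha\otimes N)\cong\bH_{G_\alpha}(\overline B_\alpha\otimes N)
\]
for every $G_\alpha$-module $N$. For trivial $\alpha$, the quotient is graded.
\end{proposition}

\begin{proof}
We homogenise, using a variable $s$ of weight one. Let the part of $U_r$ of weight $w$ act on $O[s]$ as $s^w$ times its action on $O_\alpha$. Let $Y$ be the kernel of the action map
\[
\phi\colon U_r\otimes O[s]\to O[s].
\]
It is stable under $G_\alpha$ and $U_r$. The map $z\mapsto z-\phi(z)$ identifies $U_r^+\otimes O[s]$ with $Y$ as a $k[s]$-module.

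Let $\widetilde B$ be the quotient of $B[s]$ by the elements
\[
(z-\phi(z))^q=z^q-\alpha(z)^qs^{qw},
\]
where $z$ runs over the elements of $U_r^+\otimes O$ of weight $w\le q$. Then $\widetilde B/(s-1)=B_\alpha$. Take $A$ as in Corollary~\ref{co:finite}, with $L=O$. Using the generators $O[s]$ and $Y$, we get an isomorphism of algebras $\widetilde B\cong B_0[s]\otimes A$.

Let $I$ be the ideal generated by $Y$. Each quotient $I^j/I^{j+1}$ is free over $k[s]$. Modulo $s$, it is the tensor product of the trivial $U_r$-module $B_0$ and the part of $A$ in polynomial degree $j$.

The $s$-adic and $I$-adic filtrations are finite in each weight. By Corollary~\ref{co:finite} and Lemma~\ref{le:acyclic}(ii), $I^j$ is acyclic for large $j$. Fix such a $j$. Lemma~\ref{le:vanish} gives $\bH_{G_\alpha}(I^j\otimes N)=0$. The same then holds for $I^j/(s-1)I^j$, because $s-1$ is a nonzerodivisor. So $\overline B_\alpha=\widetilde B/(I^j,s-1)$ has the required properties.
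\end{proof}

Choose a homogeneous system of parameters $t_1,\dots,t_m$ in $S^\pi$. Then $S$ is finite and free over $k[t_1,\dots,t_m]$. For $a\in k^m$, put
\[
B(a)=B/(t_1-a_1,\dots,t_m-a_m).
\]
We say that a cohomology group is \emph{built from} certain others if it is obtained from finitely many of them by long exact sequences.

\begin{corollary}\label{co:built}
For each $G$-module $N$, the group $\bH_G(B(a)\otimes N)$ is built from groups $\bH_{\pi_\alpha}(M\otimes\alpha^*N)$. Here $\alpha\in V$ satisfies $t_i(\alpha)=a_i$ for all $i$, and $M$ has finite length. When $a=0$, the map $\alpha$ is trivial, and the modules and sequences are graded.
\end{corollary}

\begin{proof}
The algebra $S/(t_i-a_i)$ is a product indexed by finitely many $\pi$-orbits of points. The group $\bH_G(B(a)\otimes N)$ decomposes accordingly.

Consider an orbit outside $V$. Choose a homogeneous function that vanishes on $V$ and nowhere on the orbit, and let $t\in S^\pi$ be its norm. By Proposition~\ref{pr:equations}, $t$ acts nilpotently on $\bH_G(B\otimes N)$, and hence on $\bH_G(B(a)\otimes N)$. It acts invertibly on the factor belonging to the orbit. So that factor is zero.

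For the orbit of $\alpha\in V$, the factor of $S/(t_i-a_i)$ has a finite equivariant filtration. Its quotients are induced from modules $k_\alpha\otimes X$, where $X$ is a representation of $\pi_\alpha$. Since $B$ is flat over $S$, Shapiro's lemma reduces us to the groups $\bH_{G_\alpha}(B_\alpha\otimes X\otimes N)$.

Now apply Proposition~\ref{pr:model}. Filter $\overline B_\alpha$ by the powers of the kernel of $\overline B_\alpha\to O_\alpha$, and use \eqref{eq:shapiro}.
\end{proof}

\section{The spectrum of the cohomology ring}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
(i) Let $R=H(\pi)[\zeta^{\pm2}]$. A graded $k\pi\otimes U$-module of finite length has a finite filtration whose quotients have trivial $U$-action. By \eqref{eq:kunneth} and the theorem of Evens \cite{Ev}, its $\bH_\pi$ is finite over the noetherian ring $R$. So by Corollary~\ref{co:built}, $\bH_G(B(0)\otimes N)$ is finite over $R$.

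Put $H_j=\bH_G(B/(t_1,\dots,t_j)\otimes N)$. Its defect is bounded below, each $t_j$ has positive defect, and $H_{j-1}/t_jH_{j-1}$ embeds in $H_j$. By descending induction and the graded Nakayama lemma, $H_0=\bH_G(N)$ is finite over $R[t_1,\dots,t_m]$.

Now take the part of degree zero with defect divisible by $q$. It follows that $\bigoplus_n\Ext^n_G(\one,\Pi^{\otimes n}\otimes N)$ is finite over the algebra generated by $H(\pi)$ and the $\iota(t_i)$.

(ii) Let $G$ be infinitesimal. By (i), the map $\iota\colon S\to H(G)$ is finite. By Proposition~\ref{pr:equations} and Lemma~\ref{le:inverse}, the image of $\Spec H(G)$ in $\Spec S$ is $V$. It remains to show that the fibre over each geometric point $\alpha$ consists of $\ev_\alpha$ alone. We may extend scalars so that $\alpha$ is a $k$-point.

The algebra $B_\alpha$ is the quotient of $B$ by a regular sequence in $S$. For $N$ of finite length, the groups $\bH_G(N)$ are finite over $H(G)$ in each degree. So Nakayama's lemma gives the following equality of subsets of $\Spec H(G)$:
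\begin{equation}\label{eq:fibre}
\operatorname{supp}\bH_G(B_\alpha\otimes N)=\operatorname{supp}\bH_G(N)\cap(\text{the fibre over }\alpha).
\end{equation}
For $N=\one$, the right side is the whole fibre.

On the other hand, by Proposition~\ref{pr:model}, $\bH_G(B_\alpha)$ is built from groups \eqref{eq:shapiro}. On these, a class $\theta\in H(G)$ acts through $\alpha^*\theta$. By Lemma~\ref{le:eigen}, $\theta-\ev_\alpha(\theta)$ acts nilpotently. So the fibre is $\{\ev_\alpha\}$.

(iii) Suppose that $\alpha^*N$ has finite projective dimension over $U$. By Lemma~\ref{le:acyclic}(iv) and (i), $M\otimes\alpha^*(N\otimes N^*)$ is acyclic for every $M$. Hence $\bH_G(B_\alpha\otimes N\otimes N^*)=0$. By \eqref{eq:fibre}, $\ev_\alpha$ is not in the support of $\bH_G(N\otimes N^*)$. This module contains the class of the identity of $N$, so $\ev_\alpha$ is not in the support variety of $N$.

Conversely, suppose that a homogeneous class $\theta$ kills the identity of $N$, and that $\ev_\alpha(\theta)\ne0$. Then a shift of $N$ or of $\Pi\otimes N$ is a summand of $\operatorname{cone}(\theta)\otimes N$. Over $U$, the complex $\alpha^*\operatorname{cone}(\theta)$ is the cone of a power of $\zeta$. By \eqref{eq:W}, it has finite projective dimension. By Lemma~\ref{le:acyclic}(iv), so does $\alpha^*N$.
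\end{proof}

\section{Nilpotence and projectivity}

\begin{proof}[Proof of Theorem~\ref{th:detect}]
(ii) Restriction to subgroups preserves projectives \cite[Theorem~2.5]{EO1}. Assume conversely that $N$ becomes projective on all elementary subgroups, after all the field extensions in question.

Let $\alpha$ be a $K$-point of $V$, with image $E\subseteq G^0_K$. We first show that $N_K$ is projective over $E\times\pi_\alpha$. By hypothesis it is projective over $E\times E'$ for each elementary abelian $p$-subgroup $E'\subseteq\pi_\alpha$. So for each $E$-module $X$, the $\pi_\alpha$-module $\Hom_E(X,N_K)$ is projective over each $E'$. By Chouinard's theorem \cite{Ch}, it is projective over $\pi_\alpha$. Since $N_K$ is injective over $E$, the simple $E\times\pi_\alpha$-modules have no higher extensions with $N_K$, as required.

Suppose that $\alpha$ is nontrivial. Lemma~\ref{le:inverse}, applied to $E$, gives a class $\theta\in H(E)$ of positive degree with $\ev_\alpha(\theta)\ne0$. This class acts as zero on the projective $E\times\pi_\alpha$-module $N_K$. So it acts as zero on $\bH_{\pi_\alpha}(M\otimes\alpha^*N_K)$ for every $M$. By Lemma~\ref{le:eigen}, it also acts invertibly. These groups therefore vanish, and Corollary~\ref{co:built} gives
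\[
\bH_{G_K}(B_K(a)\otimes N_K)=0\qquad\text{for all }0\ne a\in K^m.
\]

These are the derived fibres of a complex of $k[t_1,\dots,t_m]$-modules that computes $\bH_G(B\otimes N)$. Over a noetherian ring, a complex whose derived fibres all vanish is exact. Apply this after inverting each $t_i$. We find that the $t_i$ act locally nilpotently on $\bH_G(B\otimes N)$. So they do on each of the groups
\[
H_j=\bH_G(B/(t_1,\dots,t_j)\otimes N).
\]

Now take $\alpha$ trivial. As $N$ is projective over $\pi$, we have $\bH_\pi(M\otimes N)=\hH((M\otimes N)^\pi)^\natural$. If $M$ is graded of finite length, this has bounded defect. By Corollary~\ref{co:built}, $H_m$ has bounded defect.

If $H_j$ vanishes in large defect, then $t_j$ is injective on $H_{j-1}$ in large defect. Since $t_j$ is locally nilpotent, $H_{j-1}$ vanishes there too. By descending induction, $\bH_G(N)$ vanishes in large defect. By \eqref{eq:kunneth}, $\Ext^n_G(\one,N)=0$ for large $n$.

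The hypothesis on $N$ is inherited by $X^*\otimes N$ for each simple $G$-module $X$. Hence $\Ext_G^n(X,N)=0$ for all simple $X$ and large $n$. So $N$ has finite injective dimension. Projective and injective $G$-modules coincide, and therefore $N$ is projective.

(i) We deduce this from (ii) by the argument of \cite[\S6]{BIKP}. Given $\theta\in\Ext_G^n(\one,N)$ with $n>0$, let $X$ be the homotopy colimit, in the stable module category, of
\[
\one\xrightarrow{\ \theta\ }\Sigma^nN\xrightarrow{\ 1\otimes\theta\ }\Sigma^{2n}N^{\otimes2}\longrightarrow\cdots.
\]
Since $\one$ is compact, $X$ is projective if and only if $\theta$ is nilpotent. The construction of $X$ commutes with field extension and with restriction. So (ii), applied to $X$, gives (i).
\end{proof}

\begin{thebibliography}{BIKP}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982). The numbers 1.3.13, 1.3.14, 3.1.16 and 3.1.17 in the proof of Theorem~\ref{th:U} refer to this work.

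\bibitem[Be]{Be} C.~Bendel, \emph{Cohomology and projectivity of modules for finite group schemes}, Math. Proc. Cambridge Philos. Soc. 131 (2001).

\bibitem[BIKP]{BIKP} D.~Benson, S.~B.~Iyengar, H.~Krause and J.~Pevtsova, \emph{Detecting nilpotence and projectivity over finite unipotent supergroup schemes}, Selecta Math. 27 (2021).

\bibitem[Ch]{Ch} L.~Chouinard, \emph{Projectivity and relative projectivity over group rings}, J. Pure Appl. Algebra 7 (1976).

\bibitem[CF]{CF} K.~Coulembier and J.~Flake, \emph{The Benson--Etingof--Ostrik conjecture for finite tensor categories}, arXiv:2610.04096.

\bibitem[De]{De} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Dr]{Dr} C.~Drupieski, \emph{Cohomological finite-generation for finite supergroup schemes}, Adv. Math. 288 (2016).

\bibitem[DK1]{DK1} C.~Drupieski and J.~Kujawa, \emph{Graded analogues of one-parameter subgroups and applications to the cohomology of $GL_{m|n(r)}$}, Adv. Math. 348 (2019).

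\bibitem[DK2]{DK2} C.~Drupieski and J.~Kujawa, \emph{Support schemes for infinitesimal unipotent supergroups}, Adv. Math. 384 (2021).

\bibitem[DK3]{DK3} C.~Drupieski and J.~Kujawa, \emph{Superized Troesch complexes and cohomology for strict polynomial superfunctors}, J. Pure Appl. Algebra 226 (2022).

\bibitem[Et]{Et} P.~Etingof, \emph{Koszul duality and the PBW theorem in symmetric tensor categories in positive characteristic}, Adv. Math. 327 (2018).

\bibitem[EO1]{EO1} P.~Etingof and V.~Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. 4 (2004).

\bibitem[EO2]{EO2} P.~Etingof and V.~Ostrik, \emph{On the Frobenius functor for symmetric tensor categories in positive characteristic}, J. Reine Angew. Math. 773 (2021).

\bibitem[EOV]{EOV} P.~Etingof, V.~Ostrik and S.~Venkatesh, \emph{Computations in symmetric fusion categories in characteristic $p$}, Int. Math. Res. Not. (2017).

\bibitem[Ev]{Ev} L.~Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. 101 (1961).

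\bibitem[FS]{FS} E.~Friedlander and A.~Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

\bibitem[Q]{Q} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971).

\bibitem[Su]{Su} A.~Suslin, \emph{Detection theorem for finite group schemes}, J. Pure Appl. Algebra 206 (2006).

\bibitem[SFB]{SFB} A.~Suslin, E.~Friedlander and C.~Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology} and \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).

\bibitem[To]{To} A.~Touz\'e, \emph{Troesch complexes and extensions of strict polynomial functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Tr]{Tr} A.~Troesch, \emph{Une r\'esolution injective des puissances sym\'etriques tordues}, Ann. Inst. Fourier 55 (2005).

\end{thebibliography}

\end{document}
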